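# THE NUMBER OF MODULI OF A SUBVARIETY OF A GENERIC HYPERSURFACE

Claude

*Autonomous unpublished manuscript*

## 0. Introduction

Let $X^n$ be a generic hypersurface of degree $d$ in a projective variety $W^{n+1}$, and let $Y^m\subset X$ be a subvariety of positive dimension. For large $d$ one expects $Y$ to be a complicated variety, however it is chosen. Two measures of this have been studied.

The first is the canonical bundle of a desingularization $\tilde Y$. Clemens [7], for curves in $\mathbb P^{n+1}$, and Ein [10], for smooth $W$, proved that $K_{\tilde Y}-(d+m-2n-2)H$ is effective, $H$ being the hyperplane class. Xu [19] found the least genus of a curve on a generic surface in $\mathbb P^3$, and bounded $p_g$ for divisors in higher dimension. Chiantini, Lopez and Ran [6] refined Ein's twist by means of $K_W$, and bounded the number of its sections in terms of the span of $Y$. Later work has mostly aimed at lowering $d$ (Voisin [17], Pacienza [16], Clemens–Ran [8]). It has recently led to the complete list of algebraically hyperbolic generic hypersurfaces in $\mathbb P^{n+1}$ (Coskun–Riedl [9], Yeong [20], Lou–Zhao [14]).

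The second measure is the number of moduli of $Y$. Using Nori's connectivity theorem, Voisin [18] proved that a generic $X\subset\mathbb P^{n+1}$ is not swept out by rational images of the members of a family with too few parameters. Her lower bound for the number of parameters is linear in $d$, and we know of no better one. The obvious subvarieties, the linear sections, have about $d^{m+1}/(m+1)!$ moduli.

In this paper we close this gap, for all subvarieties, sweeping or not, and in any ambient variety. The method is elementary. If $X$ varies while a variety mapping onto $Y$ stays fixed, differentiation produces vector fields along $Y$. We require the corresponding variation of $X$ to vanish on one general hyperplane after another. At each step the sheaf generated by the surviving vector fields loses either rank or degree, and this can happen at most $2n+3$ times. Differentiation goes back to Clemens, and products of general linear forms were used in [19], [5] and [6]. What is new here is the descending chain of sheaves, and its use with the tangent sheaf in place of the normal sheaf.

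Our main result (Theorem 1) says that the number of moduli $\mu(Y)$ is governed by the Hilbert function $h_Y$. We always have
$$\mu(Y)\ge h_Y(d-2n-3),$$
while some deformation of $Y$ in $X$ has at most $h_Y(d)$ moduli. The ratio of the two bounds is $1-O(1/d)$, uniformly in $Y$. A form of the theorem holds for special $X$ as well. It bounds the codimension of the locus of hypersurfaces containing a rational curve of any degree (Corollary 1.1).

For $W=\mathbb P^{n+1}$ and $d\ge 17n+13$ we then find the exact minimum of $\mu(Y)$ (Theorem 2). It is
$$\binom{d+m+1}{m+1}-(m+2)(n+2),$$
and it is attained only by linear sections. Finally we return to the problem of [6] (Theorem 3). In any $W$, the least geometric genus and the least number of moduli of an $m$-dimensional subvariety of $X$ are both
$$\alpha\, d^{m+1}/(m+1)!+O(d^m),$$
where $\alpha$ is the least degree of an $(m+1)$-dimensional subvariety of $W$.

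Our bounds say nothing when $d<2n+3$. In particular they do not recover Voisin's results [18] on $K$-trivial hypersurfaces.

## 1. Moduli and the Hilbert function

We work over $\mathbb C$, and varieties are integral. Fix a countable algebraically closed field $k_0\subset\mathbb C$ and a projective variety $W\subset\mathbb P=\mathbb P^r$ of dimension $n+1$, defined over $k_0$, with arbitrary singularities. For a reduced closed $Z\subset \mathbb P$ let $R_Z$ be its homogeneous coordinate ring, and put $h_Z(j)=\dim R_{Z,j}$, which is zero for $j<0$.

Choose a basis of $R_{W,d}$ consisting of monomials. Let $F\in R_{W,d}$ be nonzero, with zero set $X\subset W$. For a field $k$ between $k_0$ and $\mathbb C$, let $k(F)$ be the field generated over $k$ by the coefficients of $F$. We call $X$ *generic* if these coefficients are algebraically independent over $k_0$. This excludes only a countable union of hypersurfaces in $R_{W,d}$.

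Let $k\supset k_0$ be an algebraically closed subfield of $\mathbb C$. A complex variety $Y$ is *dominated over $k$* if there are a variety $Y_0$ over $k$ and a dominant rational map $Y_0\otimes_k\mathbb C\dashrightarrow Y$. The map need not be defined over $k$. The *number of moduli* $\mu(Y)$ is the least transcendence degree over $k_0$ of such a field $k$.

Thus, if $Y$ is a rational image of a member of a family with base $S$, defined over $k_0$, then $\mu(Y)\le\dim S$. Any given family is defined over some $k_0$, so this covers the setting of [18]. A curve of geometric genus $g$ has $\mu\le\dim M_g$. Throughout the paper we put
$$q=2n+3 .$$

**Theorem 1.** *Let $Y\subset X$ be a subvariety of positive dimension.*

(a) *If $Y$ is dominated over $k$, then*
$$\operatorname{trdeg}_k k(F)\le h_W(d)-h_Y(d-q).\tag{1}$$

(b) *If $X$ is generic, then*
$$\mu(Y)\ge h_Y(d-q).\tag{2}$$
*Moreover $Y$ moves in $X$, in an irreducible family of subvarieties with the same Hilbert function in degrees $\le d$, to a subvariety $Y'$ with $\mu(Y')\le h_Y(d)$.*

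We discuss some consequences first. They use two standard facts about Hilbert functions. If $Y$ has dimension $m$ and degree $\delta$, and $\Gamma$ is a general zero-dimensional linear section of $Y$, then
$$h_Y(t)\ge\sum_{j=0}^t\binom{t-j+m-1}{m-1}h_\Gamma(j),\tag{3}$$
and $h_\Gamma$ increases strictly until it reaches $\delta$. Next, for any $Z\subset\mathbb P^r$,
$$h_Z(j)\Big/\binom{j+r}{r}\quad\text{is a nonincreasing function of } j\ge 0.\tag{4}$$
To see (4), pass to an initial ideal and join each monomial $u$ of degree $j$ to $x_iu$ by an edge of weight $1+\deg_{x_i}u$. The total weight is $j+r+1$ at each monomial of degree $j$, and $j+1$ at each monomial of degree $j+1$. So the proportion of monomials lying in the ideal cannot decrease.

By (4) we have $h_Y(d-q)\ge(1-rq/d)\,h_Y(d)$. Hence Theorem 1 determines the least number of moduli in *every* family of subvarieties of a generic $X$, up to a factor which tends to $1$ independently of the family. If $Y$ lies on no hypersurface of degree $d-q$ other than those containing $W$, then $\mu(Y)\ge h_W(d-q)$, so $Y$ needs almost as many parameters as $X$.

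For $d\ge q$, no positive-dimensional subvariety of a generic $X$ is dominated over $k_0$. In particular $X$ contains no rational curve.

If $Y$ lies on a generic complete intersection $F_1=\dots=F_c=0$ of type $(d_1,\dots,d_c)$ in $W$, then
$$\mu(Y)\ge\sum_i h_Y(d_i-q).$$
Indeed, apply (1) to each $F_i$, over the algebraic closure of $k(F_1,\dots,F_{i-1})$.

For special hypersurfaces we get the following.

**Corollary 1.1.** *Let $\Sigma$ be an irreducible closed subset of the space of hypersurfaces of degree $d$ in $W$. Suppose its very general member contains a curve $C$ of geometric genus $g$ with $h_C(d-q)\ge h$. Then $\operatorname{codim}\Sigma\ge h-\dim M_g$.*

Indeed, enlarge $k_0$ so that $\Sigma$ is defined over it, and apply (1) to a very general point $F$ of the cone over $\Sigma$. For rational curves of degree $e$, (3) now gives
$$\operatorname{codim}\Sigma\ge\epsilon(d-2n-2)-\binom{\epsilon}{2},\qquad \epsilon=\min(e,\,d-2n-2),$$
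provided $d\ge q$. So the loci of codimension less than $\binom{d-2n-1}{2}$ all come from rational curves of degree less than $d-2n-2$. The hypersurfaces of $\mathbb P^{n+1}$ containing a line have codimension $d+1-2n$, which shows that $q$ cannot be replaced by any number smaller than $2n$.

Theorem 1 rests on two lemmas, stated in the generality needed in §§2 and 3. Let $T$ be a smooth projective variety of dimension $m\geq 1$. Let $f:T\to\mathbb P$ be generically finite onto its image, and put $H=f^*\mathcal O(1)$. For divisor classes we write $A\ge B$ if $A-B$ is effective.

A globally generated coherent sheaf on $T$ has $c_1\ge0$. Indeed its torsion contributes an effective divisor, and the determinant of its torsion-free quotient has a nonzero section.

Let $\mathcal E$ be a torsion-free sheaf on $T$ with a homomorphism $\lambda:\mathcal E\to\mathcal O_T(dH)$. For a subspace $V\subset H^0(\mathcal E)$, let $E(V)\subset\mathcal E$ be the subsheaf it generates. Define the *level* of $V$ by
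$$\ell(V)=\operatorname{rk}E(V)+\frac{c_1(E(V))\cdot H^{m-1}}{H^m}.$$
Then $\ell(V)\ge1$ whenever $V\ne0$.

**Lemma 1.2.** *Suppose $\lambda(V)\neq0$. Let $D$ be a general member of a base-point free subsystem of $|H|$, and put*
$$V'=\{v\in V:\ \lambda(v)|_D=0\}.$$
*Then $c_1(E(V))\ge c_1(E(V'))$. If $E(V)$ and $E(V')$ have the same rank, then $c_1(E(V))\ge c_1(E(V'))+H$. In all cases $\ell(V')\le\ell(V)-1$.*

Now suppose $f(T)\subset X$, and write $\Theta$ for tangent sheaves. By the Euler sequence, the partial derivatives of $F$ define a homomorphism
$$\lambda=dF:\ f^*\Theta_{\mathbb P}\to\mathcal O_T(dH).$$
It kills $\Theta_T$, so it factors through $N$, the normal sheaf of $f$ modulo torsion.

For a derivation $\partial$ of $\mathbb C$ over $k$, let $F^\partial$ be the form obtained by applying $\partial$ to the coefficients of $F$. These forms fill a subspace $U_k\subset R_{W,d}$. As we are in characteristic zero,
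$$\dim U_k=\operatorname{trdeg}_k k(F).$$

**Lemma 1.3.** (i) *If $T$ is defined over $k$, there is a subspace $V\subset H^0(f^*\Theta_{\mathbb P})$ with $\lambda(V)=f^*U_k$, all of whose subspaces have level at most $q$.*

(ii) *For any $T$, there is a subspace $V\subset H^0(N)$ with $\lambda(V)=f^*U_k$ and $\operatorname{rk}E(V)\le n+1-m$.*

*Proof of Theorem 1.* (a) We may assume $d\ge q$. We first reduce to the case of a curve. Let $Y_0$ over $k$ dominate $Y$. The $k$-points of $Y_0$ at which the map is defined have Zariski dense image in $Y$. Choose finitely many of them whose images are not all equal and impose $h_Y(d-q)$ conditions on forms of degree $d-q$. There is an irreducible curve in $Y_0$ through these points, defined over $k$. Let $T$ be its smooth projective model. We obtain a nonconstant morphism $f:T\to Y$ with $h_{f(T)}(d-q)=h_Y(d-q)$. So we may assume $Y=f(T)$.

Take $V$ as in Lemma 1.3(i), and regard $R_{Y,d}$ as a subspace of $H^0(T,dH)$. Then $\lambda(V)$ is the image of $U_k$ in $R_{Y,d}$.

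Choose general linear forms $l_1,\dots,l_q$ one after another. Put $V_0=V$, and let $V_j\subset V_{j-1}$ consist of those $v$ for which $\lambda(v)$ vanishes on the divisor of $f^*l_j$. If $\lambda(V_q)\ne0$, then Lemma 1.2 applies at each of the $q$ steps and gives
$$1\le\ell(V_q)\le\ell(V)-q\le0,$$
which is absurd. Hence $\lambda(V_q)=0$, and therefore
$$\lambda(V)\cap l_1\cdots l_q\,R_{Y,d-q}=0 .$$
Since $R_Y$ is a domain, $\lambda(V)$ has codimension at least $h_Y(d-q)$ in $R_{Y,d}$. The codimension of $U_k$ in $R_{W,d}$ is at least as large. This is (1).

(b) For generic $F$ we have
$$h_W(d)\le\operatorname{trdeg}_{k_0}k+\operatorname{trdeg}_k k(F),\tag{5}$$
so (2) follows from (1).

For the last assertion, let $\mathcal H$ be the smallest subvariety of the Hilbert scheme of $W$ which is defined over $k_0$ and contains $[Y]$. Replace it by a dense open subset, defined over $k_0$, whose members are integral and have the same Hilbert function in degrees $\le d$. This subset still contains $[Y]$.

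The pairs $(Y',F')$ with $F'|_{Y'}=0$ form a subbundle of corank $h_Y(d)$ of $\mathcal H\times R_{W,d}$. It is defined over $k_0$, and its image in $R_{W,d}$ contains the generic form $F$. So it dominates $R_{W,d}$, and its fibre over $F$ has pure dimension $a=\dim\mathcal H-h_Y(d)$.

Embed $\mathcal H$ in a projective space over $k_0$ and cut it by $a$ general hyperplanes defined over $k_0$. The result has dimension $h_Y(d)$, and it meets a chosen component of the fibre through $[Y]$. A point $[Y']$ of the intersection is defined over a field of transcendence degree at most $h_Y(d)$ over $k_0$. ∎

*Proof of Lemma 1.2.* The sheaf $Q=E(V)/E(V')$ is globally generated, so $c_1(Q)\ge0$.

Suppose $Q$ is a torsion sheaf. We have $\lambda(E(V))=\mathcal I(dH)$ for a nonzero ideal sheaf $\mathcal I$. The general divisor $D$ is reduced, and none of its components lies in the zero locus of $\mathcal I$. So the map $E(V)\to\mathcal O_D(dH)$ is nonzero at each generic point of $D$. This map kills $E(V')$. Hence every component of $D$ lies in the support of $Q$, and $c_1(Q)\ge H$.

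Thus either the rank drops and the degree does not increase, or the degree drops by at least $H^m$. This gives the assertion on levels. ∎

*Proof of Lemma 1.3.* Let $\tilde\partial$ be an extension of $\partial$ to a derivation of $\mathcal O_T$ on an open set. Write $f=(f_0:\dots:f_r)$ locally, with regular functions $f_i$ having no common zero. Replacing $f_i$ by $uf_i$, for a unit $u$, replaces $\tilde\partial f_i$ by $u\,\tilde\partial f_i+(\tilde\partial u)f_i$. So $(\tilde\partial f_0,\dots,\tilde\partial f_r)$ defines a section $v(\tilde\partial)$ of
$$f^*\Theta_{\mathbb P}=\mathcal O_T(H)^{r+1}/\mathcal O_T$$
on that open set. Applying $\tilde\partial$ to the identity $F(f_0,\dots,f_r)=0$ gives
$$\lambda(v(\tilde\partial))=-f^*F^\partial.\tag{6}$$

Say $f_0\neq 0$, and let $L\subset\mathbb C(T)$ be the field generated over $k$ by the $f_i/f_0$. As $W$ is defined over $k$, we have $\operatorname{trdeg}_kL\le n+1$. At the generic point of $T$, the vector $v(\tilde\partial)$ has affine coordinates $\tilde\partial(f_i/f_0)$. It therefore lies in the linear image of $\operatorname{Der}_k(L,\mathbb C(T))$, a $\mathbb C(T)$-vector space of dimension at most $n+1$. Taking $\partial=0$, we see that this image contains the $m$-dimensional image of $\Theta_T$.

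(i) If $T=T_0\otimes_k\mathbb C$, take the global extension $\tilde\partial=1\otimes\partial$, and let $V$ be the space of the resulting sections. By (6), $\lambda(V)=f^*U_k$. Any subspace of $V$ generates a sheaf $E$ of rank $\rho\le n+1$.

The bundle $f^*\Theta_{\mathbb P}(-H)$ is globally generated, with $c_1=H$. Its quotient by $E(-H)$ therefore has $c_1\geq 0$, which means $c_1(E)\le(\rho+1)H$. The level is thus at most $2\rho+1\le q$.

(ii) As $T$ is smooth, extensions $\tilde\partial$ exist on every affine open set, and any two differ by a vector field. So the $v(\tilde\partial)$ glue to a section of $N$. These sections form the required space $V$. ∎

**Remark.** The same chain, applied to $N$, gives the theorem of Clemens and Ein. We include the argument because we need it for singular $W$.

**Corollary 1.4** (cf. [7], [10]). *If $X$ is generic and $Y\subset X$ has dimension $m\ge1$, then $K_{\tilde Y}\ge(d+m-2n-2)H$. In particular a curve of degree $\delta$ and geometric genus $g$ on $X$ satisfies*
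$$2g-2\ge(d-2n-1)\delta.\tag{7}$$

*Proof.* Take $T=\tilde Y$, $k=k_0$, and $V$ as in Lemma 1.3(ii). Then $\lambda(V)=R_{Y,d}$, and $E=E(V)$ has rank $\rho\le n+1-m$. Form the chain $V_0\supset\dots\supset V_d$ as above. The space $\lambda(V_d)$ contains $l_1\cdots l_d\neq0$, so the rank drops at most $\rho-1$ times. By Lemma 1.2, $c_1(E)\ge(d-\rho+1)H$.

The sheaf $(N/E)(-H)$ is globally generated, of rank $r-m-\rho$. Therefore
$$K_{\tilde Y}+(r+1)H\ge c_1(N)\ge(d-\rho+1)H+(r-m-\rho)H .$$
So $K_{\tilde Y}\ge(d-m-2\rho)H\ge(d+m-2n-2)H$. ∎

## 2. The exact minimum in projective space

We keep the notation of §1 and take $W=\mathbb P=\mathbb P^{n+1}$. By a *linear section* of dimension $m$ we mean the intersection of $X$ with a $\mathbb P^{m+1}$. Put
$$\nu=\binom{d+m+1}{m+1},$$
the number of coefficients in the equation of such a section.

**Theorem 2.** *Let $X\subset\mathbb P^{n+1}$ be generic of degree $d\ge17n+13$, and let $1\le m\le n$. Every $m$-dimensional subvariety $Y\subset X$ satisfies*
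$$\mu(Y)\ge\nu-(m+2)(n+2),\tag{8}$$
*and equality holds for some linear section. If $Y$ is not a linear section, then $\mu(Y)>\nu$.*

Thus every other subvariety has more moduli than any linear section of the same dimension. For example, every curve on a generic surface of degree $d\ge47$ in $\mathbb P^3$ has at least $\binom{d+2}2-12$ moduli, and this is sharp.

In the setting of [18], Theorem 2 says the following. If the very general $X$ receives a generically finite rational map from some member of a family of $m$-folds with base $S$, then $\dim S\ge\nu-(m+2)(n+2)$. The images need not sweep out $X$. We have not tried to optimize the bound on $d$.

The proof needs a version of the chain argument which uses all $m$ dimensions of $Y$, and a computation for linear sections. In the first lemma $T$, $f$, $\mathcal E$, $\lambda$ are as in Lemma 1.2, with $\mathcal E$ locally free.

**Lemma 2.1.** *Let $A$ be a space of linear forms with no common zero on $f(T)$. Let $\Gamma$ be a general zero-dimensional linear section of the image of $T$ under the map defined by $A$. Suppose $\lambda(V)\subset f^*\operatorname{Sym}^dA$ and $\ell(V)\le a$ for an integer $a\ge0$. Then*
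$$\dim\lambda(V)\le\binom{a+m-1}{m}h_\Gamma(d).$$

**Lemma 2.2.** *Let $X$ be as in Theorem 2. Then for $m\ge1$, every intersection $Y=X\cap\mathbb P^{m+1}$ is integral of degree $d$, and the pullback of $\Theta_{\mathbb P}$ to $\tilde Y$ satisfies*
$$h^0(\tilde Y,\Theta_{\mathbb P})\le(m+2)(n+2)-1 .$$

*Proof of Theorem 2.* Choose $k$ of transcendence degree $\mu(Y)$ and a variety $Y_0$ over $k$ dominating $Y$. Cut $Y_0$ down by general hyperplanes over $k$ and desingularize. We get a smooth projective $m$-fold $T$, defined over $k$, with a dominant rational map $f$ to $Y$. As $X$ contains no rational curve, $f$ is a morphism.

Let $V$ be as in Lemma 1.3(i). By (5), $U_k$ has codimension at most $\mu(Y)$, so
$$\mu(Y)\ge h_Y(d)-\dim\lambda(V).\tag{9}$$

*Case 1: $Y$ lies in a $\mathbb P^{m+1}$.* By Lemma 2.2, $Y$ is a linear section and $h_Y(d)=\nu-1$. The trace from $\mathbb C(T)$ to $\mathbb C(Y)$ carries sections of $f^*\Theta_{\mathbb P}$ to sections on the normalization of $Y$. It commutes with $\lambda$, and it multiplies $R_{Y,d}$ by $\deg f$. Hence $\dim\lambda(V)\le h^0(\tilde Y,\Theta_{\mathbb P})$. Now (8) follows from (9) and Lemma 2.2.

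*Case 2: $Y$ lies in no $\mathbb P^{m+1}$.* Then $m\le n-1$. Let $\delta=\deg Y$. A general curve section of $Y$ is not planar, so Castelnuovo's bound [1, Ch. III] gives $2g-2\le\delta^2/2-2\delta$. Comparing with (7), we find
$$\delta\ge2d-4n+2 .\tag{10}$$

Let $A$ be a general $(m+3)$-dimensional space of linear forms. It maps $Y$ birationally onto a nondegenerate variety $Y'\subset\mathbb P^{m+2}$ of degree $\delta$. Let $\Gamma\subset\mathbb P^2$ be a general zero-dimensional section of $Y'$. Put
$$w_j=\binom{d-j+m-1}{m-1},\qquad \sigma=\sum_{j=0}^dw_j\,h_\Gamma(j).$$

Apply Lemma 2.1 to $V_A=V\cap\lambda^{-1}(R_{Y',d})$, which has level at most $q$. The space $R_{Y',d}/\lambda(V_A)$ injects into $R_{Y,d}/\lambda(V)$. So (9) and (3) give
$$\mu(Y)\ge\sigma-\binom{q+m-1}{m}h_\Gamma(d).\tag{11}$$

We estimate $\sigma$ in two ways. First, by (4),
$$\sigma\ge\frac{h_\Gamma(d)}{\binom{d+2}2}\sum_jw_j\binom{j+2}2=h_\Gamma(d)\,\frac{\binom{d+m+2}{m+2}}{\binom{d+2}{2}} .$$
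Hence the term subtracted in (11) is at most $\theta\sigma$, where
$$\theta=\prod_{i=1}^m\frac{(q-1+i)(i+2)}{i\,(d+2+i)} .$$
The first factor is $3q/(d+3)$. The others are at most $1$, since $d\ge 4n+2+i$. Thus $1-\theta\ge(d-6n-6)/(d+3)$.

Second, the points of $\Gamma$ are in linear general position, so $h_\Gamma(j)\ge\min(\delta,2j+1)$ by [1, Ch. III]. By (10), for $j\le d$ this is at least $(2j+1)(2d-4n+2)/(2d+1)$. Moreover
$$\sum_jw_j(2j+1)=\nu\,\frac{2d+m+1}{d+m+1}\ge\nu\,\frac{2d+1}{d+n}.$$

Putting these estimates together,
$$\mu(Y)\ge(1-\theta)\sigma\ge\nu\,\frac{(2d-4n+2)(d-6n-6)}{(d+n)(d+3)} .$$
The numerator exceeds the denominator by
$$d(d-17n-13)+24n^2+9n-12>0 .$$
So $\mu(Y)>\nu$.

*Equality in (8).* Let $\Phi$ be the map $B\mapsto F\circ B$, from injective linear maps $B:\mathbb C^{m+2}\to\mathbb C^{n+2}$ to forms of degree $d$ in $m+2$ variables. We claim that $\Phi$ is generically finite onto its image. (For hyperplane sections compare [15].)

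The differential of $\Phi$ at the standard inclusion is injective exactly when the $n+2$ partial derivatives of $F$, restricted to $\mathbb C^{m+2}$, have no linear syzygy. This is an open condition on $F$, defined over $\mathbb Q$. It holds for
$$\sum_{i=0}^{m+1}x_i^d+\sum_{j=1}^{n-m}x_{m+1+j}\,x_0^{2j}x_1^{d-1-2j},$$
whose restricted partials are monomials, no two of which have a common multiple of degree $d$. So it holds for generic $F$, proving the claim.

The image of $\Phi$ thus has dimension $(m+2)(n+2)$. It meets a general affine subspace of that codimension, which we may take to be defined over $\mathbb Q$. A point of the intersection is the equation of a linear section, and its coefficients have transcendence degree at most $\nu-(m+2)(n+2)$. ∎

*Proof of Lemma 2.1.* We use induction on $m$ and $a$. We may assume $\lambda(V)\ne0$, so that $a\ge1$. Let $D$ be the divisor of a general element of $f^*A$, and let $V'$ be as in Lemma 1.2. Then $\ell(V')\le a-1$ and
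$$\dim\lambda(V)=\dim\lambda(V')+\dim\lambda(V)|_D .$$
If $m=1$, then $D$ is reduced with image $\Gamma$. The last term is at most $h_\Gamma(d)$, and we conclude by induction on $a$.

If $m\ge2$, then $D$ is smooth and irreducible by Bertini's theorem, and it contains no associated point of $\mathcal E/E(V)$. So $E(V)|_D$ injects into $\mathcal E|_D$, and the restriction of $V$ to $D$ has the same level as $V$. By induction,
$$\dim\lambda(V)\le\left[\binom{a+m-2}{m}+\binom{a+m-2}{m-1}\right]h_\Gamma(d)=\binom{a+m-1}{m}h_\Gamma(d).\qquad∎$$

*Proof of Lemma 2.2.* The planes in $\mathbb P^{n+1}$ form a family of dimension $3n-3$. Among ternary forms of degree $d$, the reducible ones (including $0$) have codimension at least $d-1>3n-3$. Integral plane curves of degree $d$ and geometric genus $g$ depend on at most $3d+g-1$ parameters [13]. So those with $g=\binom{d-1}2-t$ have codimension at least $t$.

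It follows that every plane section $C$ of the generic $X$ is an integral curve of degree $d$ with $t\le3n-3$. In particular all linear sections of positive dimension are integral of degree $d$.

Put $\tau_j(Y)=h^0(\tilde Y,\Theta_{\mathbb P}(-j))$. We first compute these numbers for $Y=C$. The adjoint ideal $\mathcal A\subset\mathcal O_{\mathbb P^2}$ of $C$ has colength $t\le d-4$, so it is $(d-4)$-regular. For every $i$, the space $H^0(\mathcal A(d-3+i))$ surjects onto $H^0(K_{\tilde C}+iH)$, and it maps isomorphically when $i\le 2$. This has two consequences.

First, $h^0(K_{\tilde C}-H)=\binom{d-2}2-t$, so $h^0(\tilde C,H)=3$ by Riemann–Roch. Second, multiplication by linear forms
$$H^0(K_{\tilde C}+(j-1)H)^{\oplus(n+2)}\to H^0(K_{\tilde C}+jH)$$
is surjective for all $j\ge0$. By Serre duality, the Euler sequence
$$0\to\mathcal O_{\tilde C}(-j)\to\mathcal O_{\tilde C}(1-j)^{n+2}\to\Theta_{\mathbb P}(-j)|_{\tilde C}\to0$$
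is then exact on global sections. Hence
$$\tau_0(C)=3(n+2)-1,\qquad\tau_1(C)=n+2,\qquad\tau_2(C)=0 .$$

For $m\ge2$, restriction to general curve sections gives $\tau_2(Y)=0$. If $Y_1$ is a general hyperplane section of $Y$, then $\tau_j(Y)\le\tau_{j+1}(Y)+\tau_j(Y_1)$. By induction on $m$ we get $\tau_1(Y)\le n+2$, and then $\tau_0(Y)\le(m+2)(n+2)-1$. ∎

## 3. The least genus in any variety

We return to an arbitrary $W\subset\mathbb P^r$. For $1\le m\le n$, let $\alpha=\alpha(W,m)$ be the least degree of an $(m+1)$-dimensional subvariety of $W$.

**Theorem 3.** *For every integer $s\ge1$ there is a constant $c=c(W,s)$ with the following property. Let $X\subset W$ be generic of degree $d\ge c$, and let $Y\subset X$ be a subvariety of dimension $m\ge1$. Then either $Y=X\cap Z$ for an $(m+1)$-dimensional subvariety $Z\subset W$ of degree less than $s$, or*
$$\min\{\mu(Y),\,p_g(\tilde Y)\}\ge\frac{s\,d^{m+1}}{(m+1)!}-c\,d^m .\tag{12}$$
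*The least value of $\mu(Y)$ and the least value of $p_g(\tilde Y)$, over all $m$-dimensional subvarieties of $X$, are both*
$$\frac{\alpha\,d^{m+1}}{(m+1)!}+O(d^m).$$
*For large $d$ they are attained only by intersections $X\cap Z$ with $\deg Z=\alpha$.*

For example, let $W$ be a smooth quadric. Then $\alpha=1$ if $2m+1\le n$, and $\alpha=2$ otherwise. So the least genus on $X$ is asymptotically that of a hypersurface of degree $d$ in $\mathbb P^{m+1}$ in the first range, and twice that in the second.

When $W=\mathbb P^{n+1}$, Chen and Yang [2] proved that subvarieties of degree $O(d)$ are intersections $X\cap Z$, by comparing genus bounds on $X$ with those of Castelnuovo and Halphen. We make the same comparison. The necessary Halphen-type estimate is essentially that of [4], combined with the lifting theorem of [3]. We give a short proof of the form we use.

**Lemma 3.1.** *Given $r$ and $s$, there is a constant $c_1$ with the following property. Let $Y\subsetneq\mathbb P^r$ be a subvariety of dimension $m\geq 1$ and degree $\delta\ge c_1$, lying on no $(m+1)$-dimensional subvariety of degree less than $s$. Then a general zero-dimensional section $\Gamma$ of $Y$ satisfies*
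$$h_\Gamma(j)\ge\min(\delta,sj)-c_1\qquad\text{for all }j\ge0 .$$

*Proof of Theorem 3.* All constants below depend only on $W$ and $s$. A general curve section of $Y$ has degree $\delta=\deg Y$, and its geometric genus $g$ satisfies $2g-2\le\delta(\delta-3)$. So (7) gives
$$\deg Y\ge d-2n+2\tag{13}$$
for every positive-dimensional subvariety of $X$. In particular $\delta$ is large when $d$ is.

Let $s'$ be the smaller of $s$ and the least degree of an $(m+1)$-dimensional subvariety of $\mathbb P^r$ containing $Y$. Apply Lemma 3.1 with $s'$. Since $h_\Gamma$ increases strictly until it reaches $\delta$, Castelnuovo's inequality [12] gives
$$g\le\sum_{j\ge1}(\delta-h_\Gamma(j))\le\frac{\delta^2}{2s'}+c_2\delta .$$
Comparing with (7), we obtain
$$\delta\ge s'd-c_3 .\tag{14}$$

Suppose $s'=s$. By (14) and Lemma 3.1, $h_\Gamma(j)\ge sj-c_4$ for $j\le d$. By Theorem 1 and Corollary 1.4, both $\mu(Y)$ and $p_g(\tilde Y)$ are at least $h_Y(d-q)$. By (3),
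$$h_Y(d-q)\ge s\binom{d-q+m}{m+1}-c_4\binom{d-q+m}{m},$$
and (12) follows.

Suppose $s'<s$, and let $Z\supset Y$ have dimension $m+1$ and degree $s'$. Then $Z\subset W$, since otherwise Bézout's theorem, applied to $Z$ and an equation of $W$, would bound $\delta$. Also $Z\not\subset X$, by (13). The cycle cut on $Z$ by $F$ has degree $s'd$ and contains $Y$. By (14) the residual cycle has degree at most $c_3$, so by (13) it is zero. Thus $Y=X\cap Z$.

For $s=\alpha$ the first alternative cannot occur, and (12) gives the lower bound for the two minima. For the upper bound, take $Z\subset W$ of dimension $m+1$ and degree $\alpha$. Since $k_0$ is algebraically closed, we may take $Z$ defined over $k_0$. By Bertini's theorem $Y=X\cap Z$ is a variety, and its preimage in a desingularization $\tilde Z$ is smooth. Then
$$\mu(Y)\le h_Z(d),\qquad p_g(\tilde Y)\le h^0(K_{\tilde Z}+dH)+h^1(K_{\tilde Z}).$$
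Both right-hand sides equal $\alpha d^{m+1}/(m+1)!+O(d^m)$. The last assertion follows by taking $s=\alpha+1$. ∎

*Proof of Lemma 3.1.* Write $\Gamma=Y\cap\Lambda$, with $\Lambda$ general in the Grassmannian $G$ of linear spaces of codimension $m$. By the uniform position theorem [12], any $h_\Gamma(j)$ points of $\Gamma$ impose independent conditions on forms of degree $j$, and
$$h_\Gamma(i+j)\ge\min\{\delta,\ h_\Gamma(i)+h_\Gamma(j)-1\}.$$
Put $j_0=2s^2$. If $h_\Gamma(j_0)>sj_0$, iterating this inequality gives $h_\Gamma(j)\ge\min(\delta,sj)-sj_0$, and we are done. So assume $h_\Gamma(j_0)\le sj_0$.

The forms of degree $j_0$ vanishing on $\Gamma$ cut out a subset of $\Lambda$ with at most $j_0^{\,r}$ irreducible components [11, Example 8.3.1]. One component $B$ contains at least $\delta/j_0^{\,r}$ points of $\Gamma$, and we may assume that this number exceeds $\binom{r+s}{s}$. Then $\dim B\ge1$, and $h_B(j_0)\le h_\Gamma(j_0)\le sj_0$.

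A variety of dimension at least $2$ has $h(j_0)\ge\binom{j_0+2}2>sj_0$. A curve of degree greater than $s$ has $h(j_0)\ge(s+1)(j_0+1)-\binom{s+1}2>sj_0$, by (3). So $B$ is a curve of degree $b\le s$.

The curve $B$ is cut out by forms of degree $b$, namely by cones, and scheme-theoretically so at its smooth points. Each of these forms vanishes at more than $h_\Gamma(b)$ points of $\Gamma$, hence on all of $\Gamma$. So $\Gamma\subset B$.

**Claim.** *$Y$ lies on an $(m+1)$-dimensional variety of degree $b$.*

Granting the Claim, we have $b=s$. If $sj<\delta$, a form of degree $j$ vanishing on $\Gamma$ vanishes on $B$, by Bézout's theorem. So $h_\Gamma(j)=h_B(j)\ge sj-s^2$ in this range. As $h_\Gamma$ is nondecreasing, the lemma follows.

*Proof of the Claim.* We may assume $\delta>s(s+1)$. Then $B=B_\Lambda$ is the only integral curve of degree at most $s$ containing $\Gamma$. So the curves $B_\Lambda$ form an algebraic family over a dense open subset of $G$. Let $P$ be a local section of the vector bundle whose fibre at $\Lambda$ consists of the forms of degree $b$ on $\mathbb P^r$ vanishing on $B_\Lambda$. For a tangent vector $u$ at $\Lambda$, let $P_u$ be the derivative of $P$ along $u$.

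Let $\hat\Lambda\subset\mathbb C^{r+1}$ be the cone over $\Lambda$. We regard $u$ as a linear map $\hat\Lambda\to\mathbb C^{r+1}/\hat\Lambda$. Such maps are sums of terms $l\otimes w$, with $l$ a linear form on $\hat\Lambda$.

If $y\in\Gamma$ and $u(y)=0$, then $u$ is tangent to the family of spaces $\Lambda'$ through $y$. Along this family $y\in Y\cap\Lambda'\subset B_{\Lambda'}$, so $P_u(y)=0$. Taking $u=(l'(y)l-l(y)l')\otimes w$, we see that the form
$$l'\,P_{l\otimes w}-l\,P_{l'\otimes w}$$
vanishes on $\Gamma$. It has degree $b+1$, and $\delta>b(b+1)$, so it vanishes on $B$. Consequently, for *every* $z\in B$,
$$u(z)=0\quad\Longrightarrow\quad P_u(z)=0 .\tag{15}$$

Let $I=\{(\Lambda,z):z\in B_\Lambda\}$, an irreducible variety of dimension $\dim G+1$. At a general point, its tangent space consists of the pairs $(u,\zeta)$ with $P_u(z)+dP_z(\zeta)=0$ for all $P$. By (15) it contains $(u,0)$ whenever $u(z)=0$, which is $m$ linear conditions on $u$. So the projection $I\to\mathbb P^r$ has rank at most $m+1$.

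Let $Z$ be the closure of its image. Then $Z$ contains $Y$, and $Z\cap\Lambda$ contains the curve $B_\Lambda$. Hence $\dim Z=m+1$. By Bertini's theorem $Z\cap\Lambda$ is an integral curve of degree $\deg Z$, so it equals $B_\Lambda$, and $\deg Z=b$. ∎
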